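\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\IMG}{\operatorname{IMG}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\0}{{\tt 0}}
\newcommand{\1}{{\tt 1}}
\newcommand{\ovl}[1]{\overline{#1}}
\newcommand{\Intro}[1]{{\small #1}\par\medskip}
\newcommand{\Remark}{\par\medskip\noindent{\sc Remark. }}

\begin{document}

\title[Hubbard trees and near-exponential growth]
{Hubbard trees and near-exponential growth\\[2mm]
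of iterated monodromy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Some postcritically finite polynomials have iterated monodromy groups of
intermediate growth; the best known examples are the group of $z^2+i$ and the
Fabrykowski--Gupta group. The known bounds left open whether these groups grow
at most like $\exp(n^\beta)$ for some $\beta<1$, as the first Grigorchuk group
does.

We prove that they do not. For every postcritically finite polynomial, except
for power maps and Chebyshev polynomials up to sign and conjugacy, the ball of
radius $n$ in the iterated monodromy group has at least
$\exp\bigl(n\,e^{-C\sqrt{\log n}}\bigr)$ elements when $n$ is large. The same
holds for the group of every $\star$-periodic or preperiodic kneading sequence
other than $\1\ovl\0$, whether or not the sequence is admissible.

The proof treats the Hubbard tree and its embedding separately. The embedding
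supplies an adding machine. The tree is thin, and this forces all group elements
to agree with powers of the adding machine near the points of a dense open set.
\end{abstract}

\maketitle

\section{Introduction}

A postcritically finite polynomial can be described by a finite tree, its
\emph{Hubbard tree} \cite{DH}, and also by a finitely generated group, its
\emph{iterated monodromy group} \cite{Nek}. The groups obtained in this way
attracted attention because some of them have intermediate growth: the number
$v(n)$ of elements of word length at most $n$ grows faster than every
polynomial and more slowly than every exponential.

We ask how slowly such a group can grow. The map $z^d$ gives the group $\Z$, and
the Chebyshev polynomials and their negatives give the infinite dihedral group.
We show that for all other postcritically finite polynomials, of any degree,
\begin{equation}\label{EqMain}
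v(n)\ \ge\ \exp\Bigl(n\,e^{-C\sqrt{\log n}}\Bigr)
\qquad\text{for all large $n$,}
\end{equation}
where $C$ depends on the group and its generators
(Theorem~\ref{ThmMain}). In particular the \emph{volume exponent}
$\lim\log\log v(n)/\log n$ exists and equals $1$. So a polynomial never gives a
group whose growth is superlinear and bounded by $\exp(n^\beta)$ with $\beta<1$.

Bux and P\'erez \cite{BuP} proved that the group of $z^2+i$ has subexponential
growth, and further quadratic examples were found in \cite{DKRWZ}. Other
polynomials give exponential growth, even among those with dendrite Julia sets
\cite{HM}. The most precise estimates concern the Fabrykowski--Gupta group
\cite{FG}, which is the iterated monodromy group of a cubic polynomial
\cite[Chapter~6]{Nek}. Bartholdi and Pochon \cite{BaP} showed that, up to
rescaling $n$,
\[
\exp\bigl(n^{\log3/\log6}\bigr)\ \le\ v(n)\ \le\
\exp\bigl(n(\log\log n)^2/\log n\bigr).
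\]
Our result raises the exponent $\log3/\log6\approx0.613$ to its true value $1$.
To our knowledge, the volume exponent was not known for any polynomial whose
group has intermediate growth. For comparison, the first Grigorchuk group has
volume exponent $0.767\dots$, by work of Erschler and Zheng \cite{EZ}.

The closest earlier lower bound is due to Erschler \cite{Er}. She obtained
$\exp(n/\log^{2+\varepsilon}n)$ for a group that belongs to an obstructed
topological polynomial (see \cite{BN}). Her argument reads off information from
germs that a certain element of infinite order leaves unchanged. For $z^2+i$ and
for the Fabrykowski--Gupta group, the groups of germs have prime order and the
adding machine exhausts them. Our argument uses no random walks and needs no
spare germs.

For the groups of kneading sequences we use the trees of Bruin and
Schleicher \cite{BS}. They regard the
Hubbard tree as an abstract object that is determined by the kneading sequence,
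and they treat its embedding into the plane as a separate question. An invariant
embedding exists precisely when the tree has no \emph{evil} orbit of branch
points. These two ingredients play different roles in the group. A cyclic order
of the postcritical points gives an adding machine $\tau$. It suffices that this
order be periodic under pull-back, so evil orbits do no harm. The abstract tree
controls where a group element fails to be locally a power of $\tau$. Since the
tree omits some finite itinerary, this happens only on a nowhere dense set.

Here is how this leads to growth. The group acts on a rooted tree, and one wants
short words that act in a prescribed way below each vertex of some deep level.
The usual substitutions move an element $j$ levels down at the price of
exponentially many copies of it. We do this with a \emph{bounded} number of
copies, and with powers of $\tau$ in between. Indeed, the commutator of an
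element with $\tau^{d^j}$ has small support, and boundedly many translates of
this support have only one vertex in common. A suitable power of $\tau$ acts as
$\tau$ below all vertices of a level at once. Therefore the same word can be run
below many vertices simultaneously, and the powers of $\tau$ are paid for only
once.

Some of the tools are familiar. Counting products of commuting elements with
disjoint supports is a standard source of lower bounds, and it is close to the
cube independent elements of \cite{EZ}. The double commutator in
Proposition~\ref{PropReproduce} is a classical device from the theory of branch
groups \cite{Gr}. Thinness of Hubbard trees is also known in the form that core
entropy is not maximal. The new step is the bounded isolation of a vertex in
Proposition~\ref{PropIsolate}, together with its parallel use. We do not
determine the growth functions up to equivalence, and we do not address which
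polynomials give subexponential growth.

The paper is organized as follows. Section~\ref{SecGroups} introduces
\emph{sparse} groups and uses Hubbard trees to show that the groups of kneading
sequences and of polynomials are sparse. Section~\ref{SecIsolate} contains the
construction that isolates a vertex in a sparse group. In
Section~\ref{SecGrowth} we state the main theorem and deduce it from this
construction.

\section{Hubbard Trees and Their Groups}
\label{SecGroups}

\Intro{We first name the property of a group on which the growth estimate
depends. We then verify it for the group of a kneading sequence, using only the
abstract Hubbard tree, and for polynomials of arbitrary degree.}

Fix $d\ge2$ and let $\Z_d=\varprojlim\Z/d^j\Z$. The coset $m+d^j\Z_d$ is called a
\emph{vertex of level $j$} and is denoted $(j,m)$. An \emph{automorphism} is a
bijection of $\Z_d$ that permutes the vertices of each level. We compose from
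right to left and write $[g,h]=g^{-1}h^{-1}gh$. The \emph{adding machine} is
$\tau(z)=z+1$. A \emph{translation} always means $z\mapsto z+c$ with $c\in\Z$.

\begin{definition}[Sections and Self-Similar Groups]
\label{DefSection}
For an automorphism $g$ and $0\le m<d^j$, write
\[
g(m+d^jz)=m'+d^jh(z)\qquad\text{with } 0\le m'<d^j .
\]
The automorphism $h=g|_{j,m}$ is the \emph{section} of $g$ at $(j,m)$. A group
$G$ is \emph{self-similar} if it contains all sections of its elements. It is
\emph{contracting} if there is a finite set $\cN\subset G$ that contains, for
each $g\in G$, all sections of $g$ of sufficiently large level. It is
\emph{self-replicating} if each of its elements is the section at $(1,0)$ of an
element of $G$ that fixes this vertex.
\end{definition}

\begin{definition}[Singular Points and Sparse Groups]
\label{DefSparse}
An automorphism $g$ is \emph{regular} at $\xi\in\Z_d$ if it agrees with a
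translation near $\xi$. The remaining points form the closed set $\Sing(g)$, and
$g$ is \emph{singular} if $\Sing(g)\ne\emptyset$. A contracting self-similar
group $G$ is \emph{sparse} if it contains $\tau$ and a singular element, and if
$\Sing(g)$ is nowhere dense for all $g\in G$.
\end{definition}

The following rules are immediate:
\begin{gather}
\Sing(g^{-1})=g(\Sing(g)),\qquad
\Sing(gh)\subset\Sing(h)\cup h^{-1}(\Sing(g)),\notag\\
\Sing(g)\cap(j,m)=m+d^j\Sing(g|_{j,m}).\label{EqSing}
\end{gather}
So the automorphisms with nowhere dense singular set form a group. A composition
is singular at a point if exactly one factor is singular at the corresponding
point. By compactness, a non-singular automorphism is a translation on each
vertex of some level.

\begin{lemma}[Existence of Singular Elements]
\label{LemExist}
A finitely generated self-replicating group $G\ne\langle\tau\rangle$ that
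contains $\tau$ has a singular element.
\end{lemma}

\begin{proof}
Otherwise there is a $j$ such that the generators, and hence all elements of
$G$, are translations on each vertex of level $j$. Then all sections of level $j$
lie in $\langle\tau\rangle$. But every element of $G$ is such a section.
\end{proof}

We now recall the trees of \cite{BS}. An \emph{(abstract) Hubbard tree} is a
finite tree $T$ with a continuous surjection $f\colon T\to T$ that is at most
two-to-one and locally injective except at a critical point $c_0$. The orbit
$c_j=f^j(c_0)$ is finite and contains all endpoints, and $c_1\ne c_0$. Moreover,
the arc between any two distinct branch points or points of this orbit has an
iterated image containing $c_0$. By \cite[Lemma~2.3]{BS}, the set
$T\setminus\{c_0\}$ consists of a component $T_\1\ni c_1$ and at most one further
component $T_\0$, and every arc without $c_0$ in its interior is mapped
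homeomorphically. In particular $f$ is injective on each $T_x\cup\{c_0\}$.

Itineraries are taken with respect to $T_\0$, $T_\1$ and $T_\star=\{c_0\}$, and
the \emph{kneading sequence} $\nu$ is the itinerary of $c_1$. It is
\emph{$\star$-periodic} if $c_0$ is periodic, and \emph{preperiodic} otherwise.
Every $\star$-periodic or strictly preperiodic sequence starting with $\1$ is the
kneading sequence of a Hubbard tree \cite{BKS}. The sequence is
\emph{admissible} if it comes from a quadratic polynomial; we do not assume this.
Put $P=\{c_j:j\ge1\}$.

\begin{definition}[The Group of a Kneading Sequence]
\label{DefKneadingGroup}
The group $K_\nu$ acts on $\{\0,\1\}^{\mathbb N}$ and has one generator $s_p$ for
each $p\in P$. For $p\ne c_1$, put $s_p(xw)=x\,s_{p'}(w)$ if there is a
$p'\in P\cap T_x$ with $f(p')=p$, and $s_p(xw)=xw$ otherwise. Finally put
$s_{c_1}(\0w)=\1w$ and $s_{c_1}(\1w)=\0\,s_{c_0}(w)$, where $s_{c_0}$ means the
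identity if $c_0\notin P$.
\end{definition}

These are the groups of Bartholdi and Nekrashevych \cite{BN}. For admissible
$\nu$ they are the iterated monodromy groups of the quadratic polynomials. For a
finite binary word $u$, define $g|_u$ by $g(uw)=g(u)\,g|_u(w)$. The groups
$K_\nu$ are contracting with respect to these sections \cite{BN}. For a word in
the generators, we compute sections letter by letter and obtain a word again.

\begin{lemma}[A Missing Itinerary]
\label{LemMissing}
If $\nu\ne\1\ovl\0$, then there is a finite word in $\0$ and $\1$ with which no
itinerary of a point of $T$ begins.
\end{lemma}

\begin{proof}
We first observe:
\begin{quote}
$(*)$ if $y\in[c_1,y']$ and the itinerary of $y$ begins with $\0^\ell$, then so
does the itinerary of $y'$.
\end{quote}
Indeed, $y\in T_\0$ gives $y\in[c_0,y']$. Hence $y'\in T_\0$ and
$f(y)\in[c_1,f(y')]$, and we can repeat the argument.

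At most one of $\0\1\ovl\0$ and $\1\1\ovl\0$ is a shift of $\nu$, and $\nu$ has
only finitely many shifts. So we can choose $x\in\{\0,\1\}$ and $\ell\ge1$ such
that no shift of $\nu$ begins with $x\1\0^\ell$, and $\nu$ does not begin with
$\1\0^\ell$.

Suppose that the itinerary of $z\in T$ begins with $x\1\0^\ell$. Choose an
endpoint $e$ with $z\in[c_0,e]$. Then $e\in T_x$ and
\[
f(z)\in[c_1,f(e)]\subset[c_1,c_0]\cup[c_0,f(e)] .
\]
If $f(z)\in[c_1,c_0]$, then $f^2(z)\in[c_1,c_2]$, and $(*)$ shows that $\nu$
begins with $\1\0^\ell$. This was excluded. Hence $f(z)\in[c_0,f(e)]$, so that
$f(e)\in T_\1$ and $f^2(z)\in[c_1,f^2(e)]$. By $(*)$, the itinerary of $e$ begins
with $x\1\0^\ell$. But $e\in P$, so its itinerary is a shift of $\nu$, a
contradiction.
\end{proof}

A \emph{contour} is a word that contains each generator $s_p$ exactly once.
Contours take the place of embeddings of $T$ into the plane.

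\begin{lemma}[Periodic Contours]
\label{LemContour}
There is a periodic sequence of contours $\theta_0,\theta_1,\dots$ with
$\theta_j^2|_\0=\theta_{j+1}$ as words. If $\omega$ is its period and
$d=2^\omega$, then $\{\0,\1\}^{\mathbb N}$ can be identified with $\Z_2=\Z_d$ so
that $\theta_0=\tau$ and $K_\nu$ is self-similar, self-replicating and
contracting in the sense of Definition~\ref{DefSection}.
\end{lemma}

\begin{proof}
Only $s_{c_1}$ changes the first symbol. So a contour $\theta$ changes the first
symbol, and in computing $\theta^2|_\0$ each generator is read once at $\0$ and
once at $\1$. Each generator occurs as $s_p|_x$ for exactly one pair $(p,x)$.
Hence $\theta^2|_\0$ is again a contour. There are finitely many contours, so
this operation has a periodic orbit $(\theta_j)$.

By induction on the length, each $\theta_j$ is transitive on the binary words of
any given length. So $z\mapsto\theta_j^z(\ovl\0)$ extends from $\Z$ to an
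isomorphism of trees $\varphi_j\colon\Z_2\to\{\0,\1\}^{\mathbb N}$. It turns
$\theta_j$ into the adding machine and satisfies
\begin{equation}\label{EqPhi}
\varphi_j(m+2z)=\theta_j^m\bigl(\0\,\varphi_{j+1}(z)\bigr).
\end{equation}
We use $\varphi_0$ as the identification. With $o=\0^{\omega j}$ and with $m'$ as
in Definition~\ref{DefSection}, we obtain
\[
g|_{j,m}=(\tau^{-m'}g\tau^m)|_o
=\bigl(\tau^{m'}|_o\bigr)^{-1}\cdot g|_{\tau^m(o)}\cdot\tau^m|_o .
\]
This lies in $K_\nu$. The words $\tau^m$ and $\tau^{m'}$ are suffixes of
$\tau^{d^j}$, so $\tau^m|_o$ and $\tau^{m'}|_o$ are suffixes of $\theta_0$. For
large $j$ the middle factor lies in a fixed finite set. Thus $K_\nu$ is
contracting.

Finally, the elements $s_p$ and $s_{c_1}^{-1}s_ps_{c_1}$ with $p\ne c_1$, and the
element $s_{c_1}^2$, fix the symbol $\0$. Their sections at $\0$ include all
generators. Applying this $\omega$ times shows that $K_\nu$ is self-replicating.
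\end{proof}

\begin{example}[A Sequence with an Evil Orbit]
The sequence $\nu=\ovl{\1\0\1\1\0\star}$ is not admissible: its tree has an evil
orbit of period $3$, whose return map exchanges two of three arms \cite{BS}.
Write $i$ for $s_{c_i}$. Up to cyclic rotation of words, the operation
$\theta\mapsto\theta^2|_\0$ has the cycle
\[
142563\to145263\to152634\to135264\to132564\to143256\to142563 .
\]
Its length is twice the period of the evil orbit. The proof of
Lemma~\ref{LemMissing} shows that the word $\0\1\0\0$ is missing from this tree.
The same word is missing from the tree of $z^2+i$, whose kneading sequence is
$\1\ovl{\1\0}$.
\end{example}

\begin{proposition}[Groups of Kneading Sequences are Sparse]
\label{PropKneading}
If $\nu\ne\1\ovl\0$ is $\star$-periodic or preperiodic, then $K_\nu$ is sparse.
\end{proposition}

\begin{proof}
The generator $s_{c_2}$ fixes the words $\0\0$ and $\0\1$ and exchanges $\1\0$
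with $\1\1$. So it is not a power of $\tau$, which permutes these four words
cyclically. By Lemmas~\ref{LemExist} and~\ref{LemContour}, it remains to show
that singular sets are nowhere dense.

Fix $j$, write $\theta=\theta_j$ and use the coordinates $\varphi_j$. Call two
elements \emph{similar} if one arises from the other or from its inverse by
multiplication with powers of $\theta$ on both sides. The two \emph{children} of
$g$ are the elements $(\theta^{-m'}g\theta^m)|_\0$ for $m\in\{0,1\}$, where
$m'\in\{0,1\}$ is chosen so that the product fixes $\0$. By \eqref{EqPhi}, they
describe $g$ on the two sets $m+2\Z_2$ in the coordinates $\varphi_{j+1}$.
Similar elements have children that are similar with respect to $\theta_{j+1}$.

A \emph{chord} is an element $u^{-1}Wu$, where the word $Wu$ is a suffix of a
power of $\theta$ and the word $W$ does not contain $s_{c_1}$. Its \emph{letter
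set} is the set $A\subset P$ of all $p$ for which $s_p$ occurs in $W$. Suppose
instead that $W$ contains $s_{c_1}$, but contains no generator twice. Then
$u\theta=W'Wu$, where $W'$ consists of the remaining generators, and
\[
(Wu)^{-1}W'(Wu)=(u^{-1}Wu)^{-1}\theta .
\]
So in this case $u^{-1}Wu$ is similar to a chord with the complementary letter
set. In particular every suffix of $\theta_0$ is similar to a chord. These
suffixes generate $K_\nu$, so it suffices to treat chords.

A chord $u^{-1}Wu$ fixes the first symbol. Its children are
$\tilde u^{-1}\,W|_x\,\tilde u$, where $\tilde u=(u\theta^m)|_\0$ and
$x=u\theta^m(\0)$. Both symbols $x$ occur. The word
$W|_x\,\tilde u=(Wu\theta^m)|_\0$ is a suffix of a power of $\theta_{j+1}$, and
$W|_x$ has the letters
\[
A_x=\{p\in P\cap T_x: f(p)\in A\}.
\]
Hence each child is similar to a chord whose letter set is $A_x$ or
$P\setminus A_x$, whichever avoids $c_1$.

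We now follow this process on the tree $T$. Choose a finite set
$Z\subset T\setminus P$ and a locally constant function
$\chi\colon T\setminus Z\to\{0,1\}$ that equals $1$ on $A$ and $0$ on
$P\setminus A$. Put $Z_x=f^{-1}(Z)\cap T_x$. Define $\chi_x$ as $\chi\circ f$ on
$T_x\setminus Z_x$ and as $0$ outside $T_x$. Since $\chi$ vanishes near $c_1$,
the function $\chi_x$ is locally constant on $T\setminus Z_x$. Moreover
$Z_x\cap P=\emptyset$, and on $P$ the function $\chi_x$ is the indicator of
$A_x$. If $\chi_x(c_1)=1$, replace $\chi_x$ by $1-\chi_x$. Then $(Z_x,\chi_x)$
describes the letter set of the new chord in the same way.

Let $x_1\dots x_r$ be the word from Lemma~\ref{LemMissing}, and apply this step
with the symbols $x_r,\dots,x_1$ in turn. The itinerary of any point in the final
set $Z$ begins with $x_1\dots x_r$, so this set is empty. The final function is
therefore constant, and the final chord has empty letter set and is trivial.

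Thus every descendant of a chord is similar to a chord, and every chord has a
descendant that is a power of the contour. This means that every vertex contains
a smaller vertex on which the given chord is a translation.
\end{proof}

\Remark
Bartholdi and Nekrashevych \cite{BN} note that $K_\nu$ is always the iterated
monodromy group of a polynomial whose degree is a power of $2$. The proof above
does not use such a realization. For $\nu=\1\ovl\0$ the group is dihedral, and
its reflections are singular everywhere.
\medskip

We turn to a postcritically finite polynomial $f$ of degree $d\ge2$, with
postcritical set $P\subset\C$, Julia set $J$ and filled Julia set $K$. The group
$\IMG(f)$ is the image of $\pi_1(\C\setminus P,t)$ under its monodromy action on
the tree of iterated preimages of a base point $t$. We use the following standard
description \cite[Chapters~5 and~6]{Nek}. Paths from $t$ to its $d$ preimages
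identify the boundary of this tree with $\Z_d$. By lifting and concatenation,
they give a path $\lambda_a$ from $t$ to each iterated preimage $a$. If a loop
$\gamma$ has the lift $\gamma_a$ from $a$ to $a'$, then its section at $a$ is
represented by the loop that follows $\lambda_a$, then $\gamma_a$, and then
$\lambda_{a'}$ backwards. The group $\IMG(f)$ is self-similar, self-replicating
and contracting.

We take $t\notin K$. As connecting paths we follow the equipotential through $t$
by $m/d$ of a turn, for $0\le m<d$, and then descend along an external ray; here
$t$ is taken on a fixed ray. Then all $\lambda_a$ avoid $K$, and the
equipotential through $t$ acts as $\tau$.

\begin{proposition}[Groups of Polynomials are Sparse]
\label{PropPolynomial}
If $f$ is not affinely conjugate to $z^d$ or to plus or minus a Chebyshev
polynomial, then $\IMG(f)$ is sparse.
\end{proposition}

\begin{proof}
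Let $T\subset K$ be the Hubbard tree of $f$ \cite{DH}, a finite tree containing
$P$. We claim that $J\not\subset T$. Otherwise $J=K$ is a finite tree. The number
of its arms at $z$ is the local degree of $f$ at $z$ times the number of arms at
$f(z)$. A branch point would have infinitely many iterated preimages, all of them
branch points. So $J$ is an arc, and we may assume that its endpoints are $\pm1$.
By the count of arms, all critical points are simple, and $f^{-1}(\{\pm1\})$
consists of $\pm1$ and the $d-1$ critical points. Hence
$d^2(f(z)^2-1)=(z^2-1)f'(z)^2$. The solutions of degree $d$ are plus and minus
the Chebyshev polynomial, which proves the claim.

Choose $z_*\in J\setminus T$ and let $g\in\IMG(f)$ be represented by a loop
$\gamma$. The iterated preimages of $t$ accumulate at $z_*$. The diameters of the
lifts of $\gamma$ under $f^j$ tend to $0$ as $j\to\infty$, because $f$ expands
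the orbifold metric \cite[\S19]{Mi}. So some lift $\gamma_a$ avoids $T$. The
section of $g$ at $a$ is then represented by a loop in $\C\setminus T$, and hence
is a power of $\tau$. This applies to all sections of $g$ as well, so $\Sing(g)$
is nowhere dense by \eqref{EqSing}.

If $\IMG(f)=\langle\tau\rangle$, then $f\circ f$ is a regular cyclic branched
cover of $\C$. Its deck transformations are the rotations of order dividing $d^2$
about one point, so $f\circ f$ has a single critical point in $\C$. Then $f$ has
a single critical point, which is its own preimage, and $f$ is conjugate to
$z^d$. This was excluded, so Lemma~\ref{LemExist} provides a singular element.
\end{proof}

\section{Isolating a Vertex}
\label{SecIsolate}

\Intro{Throughout this section, $G$ is a sparse group. From a bounded number of
conjugates of a singular element, we build a singular element that is supported
on a single vertex of prescribed level. We then arrange that input and output
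belong to the same finite set, so that the construction can be repeated with
fixed constants.}

For an automorphism $h$ and $k\ge0$, let $h^{[k]}$ be the automorphism that sends
$d^kz$ to $d^kh(z)$ and is the identity outside the vertex $(k,0)$. The map
$h\mapsto h^{[k]}$ is a homomorphism, and
\begin{equation}\label{EqCopy}
(h^{[j]})^{[k]}=h^{[j+k]},\qquad
(\tau^th\tau^{-t})^{[k]}=\tau^{d^kt}\,h^{[k]}\,\tau^{-d^kt}.
\end{equation}
Let $\ncl y$ be the group generated by the conjugates $\tau^ty\tau^{-t}$,
$t\in\Z$. It is normal in $\langle y,\tau\rangle$.

\begin{definition}[Short Products]
An element is \emph{$(C,k)$-short over $y$} if it is a product of at most $C$
factors $\tau^ty^{\pm1}\tau^{-t}$ with $|t|\le Cd^k$.
\end{definition}

\begin{lemma}[Singular Commutators]
\label{LemCommutator}
Let $g,h\in G$, where $g$ is singular and $h\ne1$. Then $[g,\tau^th\tau^{-t}]$ is
singular for some $t\in\Z$. In particular $[g,\tau]$ is singular.
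\end{lemma}

\begin{proof}
The regular points of $h^{-1}$ are dense and $h\ne1$. So there is a non-empty
open set $U$ on which $h^{-1}$ is the translation by an integer $c\ne0$. The set
$Y=\Sing(g^{-1})$ is non-empty, closed and nowhere dense. We cannot have
$Y+c\subset Y$, since then $Y$ would contain a coset of the open subgroup
$c\Z_d$. Hence there is a $\xi\in\Sing(g)$ with $g(\xi)+c\notin Y$.

The conditions $g(\xi)-t\in U$ and $\xi-t\notin\Sing(h^{-1})$ define a non-empty
open set of $t\in\Z_d$, so they hold for some integer $t$. Put
$w=\tau^th\tau^{-t}$ and apply $g^{-1}w^{-1}gw$ to the point $w^{-1}(\xi)$. The
factor $w$ is regular there, and $g$ is singular at $\xi$. Next, $w^{-1}$ is the
translation by $c$ near $g(\xi)$, and $g^{-1}$ is regular at $g(\xi)+c$. Exactly
one factor is singular, and hence so is the product.
\end{proof}

\begin{lemma}[Separating Points]
\label{LemSeparate}
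For every singular $y\in G$ there are an integer $\ell\ge1$ and a non-empty
finite set $\Xi\subset\Sing(y)$ with the following property. If $k\ge0$ and
$s\in\Z$ is not divisible by $d^k$, then for some $\xi\in\Xi$ the map $y$ is a
translation on the vertex of level $k+2\ell$ that contains $\xi+s$.
\end{lemma}

\begin{proof}
Let $\cS$ be the set of all sections of $y$, including $y$. It is closed under
taking sections, and it is finite because $G$ is contracting. So there is a
vertex $(b,w)$, with $b\ge1$ and $0\le w<d^b$, that misses $\Sing(h)$ for all
$h\in\cS$. Choose $\ell$ so large that $2^\ell\ge d^b$, and that every
non-singular $h\in\cS$ is a translation on each vertex of level $\ell$. Note that
$\ell\ge b$.

\smallskip
\emph{Claim. If $h\in\cS$ is singular and $e\in\Z$ is not divisible by $d$, then
there is an $\eta\in\Sing(h)$ such that the vertex of level $\ell$ containing
$\eta+e$ misses $\Sing(h)$.}
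\smallskip

Let $Y\subset\Z/d^\ell\Z$ be the non-empty set of vertices of level $\ell$ that
meet $\Sing(h)$. Apply \eqref{EqSing} to the sections $h|_{\ell-b,m}\in\cS$. It
shows that $Y$ misses the $d^{\ell-b}$ consecutive residues $m+d^{\ell-b}w$, where
$0\le m<d^{\ell-b}$. If the claim fails, then $Y+e\subset Y$, so $Y$ is a union of
cosets of the subgroup generated by $e$. Some prime power $p^\beta$ divides $d$
but not $e$. Thus this subgroup has order at least
$p^{\beta\ell-\beta+1}\ge2^\ell\ge d^b$, and index at most $d^{\ell-b}$. Each of
its cosets therefore meets any $d^{\ell-b}$ consecutive residues. This
contradiction proves the claim.

For $0\le a<\ell$ and $0<e<d^\ell$ with $d\nmid e$, we construct a point
$\xi_{a,e}$ digit by digit. Take its first $a$ digits from any point of
$\Sing(y)$. Suppose that its first $i$ digits have been chosen, where
$i\equiv a\pmod\ell$, and that they define a vertex $(i,m)$ meeting $\Sing(y)$.
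Apply the claim to $h=y|_{i,m}$ and $e$, and use the first $\ell$ digits of $\eta$
as the next $\ell$ digits. Since $\Sing(y)$ is closed, the resulting point
$\xi_{a,e}$ lies in it. For all $i\equiv a\pmod\ell$, the vertex of level $i+\ell$
containing $\xi_{a,e}+d^ie$ misses $\Sing(y)$. Let $\Xi$ be the set of these
points.

Now write $s=d^ie'$ with $i<k$ and $d\nmid e'$. Take $a\equiv i\pmod\ell$ and
$e\equiv e'\pmod{d^\ell}$. The section of $y$ at the vertex of level $i+\ell$
containing $\xi_{a,e}+s$ is not singular. By the choice of $\ell$, the map $y$ is
a translation on each vertex of level $i+2\ell$ inside that vertex.
\end{proof}

\begin{proposition}[Isolation with Boundedly Many Factors]
\label{PropIsolate}
For every singular $y\in G$ there are a constant $C$ and a finite set
$F(y)\subset G$ of singular elements with the following property. For each
$k\ge0$ there is a $y'\in F(y)$ such that $(y')^{[k]}$ is $(C,k)$-short over $y$.
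\end{proposition}

\begin{proof}
Let $\cS$, $\ell$ and $\Xi=\{\xi_1,\dots,\xi_r\}$ be as in
Lemma~\ref{LemSeparate} and its proof, and put $j=k+2\ell$. Choose
$0\le m_a<d^j$ with $\xi_a\in(j,m_a)$, and define
\[
\mu_a=\bigl[\tau^{-m_a}y\tau^{m_a},\ \tau^{d^j}\bigr]\qquad(1\le a\le r).
\]
Each $\mu_a$ is a product of two factors $\tau^ty^{\pm1}\tau^{-t}$ with
$|t|\le2d^j$. It fixes all vertices of level $j$, because $\tau^{d^j}$ does. If
$y$ is a translation on $(j,m_a+s)$, then $\mu_a$ is the identity on $(j,s)$. The
section of $\mu_a$ at $(j,0)$ is $[h_a,\tau]$, where $h_a=y|_{j,m_a}\in\cS$ is
singular. By Lemma~\ref{LemCommutator}, this section is singular.

Define $g_1=\mu_1$ and
\[
g_{a+1}=\bigl[g_a,\ \tau^{d^jt_a}\mu_{a+1}\tau^{-d^jt_a}\bigr]
\qquad(1\le a<r).
\]
The section of $g_{a+1}$ at $(j,0)$ is the commutator of the section of $g_a$
with $\tau^{t_a}[h_{a+1},\tau]\tau^{-t_a}$. By Lemma~\ref{LemCommutator}, we can
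choose the integers $t_a$ in turn so that all these sections are singular. The
choice needs to depend only on $(h_1,\dots,h_r)\in\cS^r$, so the $t_a$ are bounded
independently of $k$. Hence $g_r$ is $(C,k)$-short over $y$, with $C$ independent
of $k$.

If $d^k\nmid s$, then by Lemma~\ref{LemSeparate} one of the $\mu_a$ is the
identity on $(j,s)$. All elements involved fix this vertex, so the iterated
commutator $g_r$ is the identity on it as well. Thus $g_r=(y')^{[k]}$, where
$y'=g_r|_{k,0}\in G$. The element $y'$ is singular, because its section at
$(2\ell,0)$ is.

It remains to see that only finitely many $y'$ occur. Write $m_a=m+d^kn$ with
$0\le m<d^k$ and $0\le n<d^{2\ell}$. The section of $\mu_a$ at $(k,0)$ is
$[\,y|_{k,m}\,\tau^n,\ \tau^{d^{2\ell}}]$, and that of $\tau^{d^jt_a}$ is
$\tau^{d^{2\ell}t_a}$. These elements lie in a finite set independent of $k$, and
$y'$ is a fixed word in them.
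\end{proof}

The elements of $F(y)$ may be much longer than $y$, and then their constants may
be worse. The next proposition removes this difficulty.

\begin{proposition}[A Finite Set That Reproduces Itself]
\label{PropReproduce}
There are a finite set $\cY\subset G$ of singular elements and a constant $C$
such that:
\begin{enumerate}
\item for every singular $y\in G$ there are $y_*\in\cY$ and $j\ge0$ with
$y_*^{[j]}\in\ncl y$;
\item for every $y\in\cY$ and $k\ge0$ there are $y_*\in\cY$ and $j$ with
$k\le j\le k+C$ such that $y_*^{[j]}$ is $(C,j)$-short over $y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cN$ be the finite set from Definition~\ref{DefSection}. For each singular
$h\in\cN$ and each $h'\in F(h)$, use Lemma~\ref{LemCommutator} to fix a $t$ such
that $[h',\tau^th'\tau^{-t}]$ is singular. Let $\cY$ be the set of these
commutators.

(1) Choose $i$ so large that all sections of $y$ of level $i$ lie in $\cN$. One
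of them, say $h=y|_{i,m}$, is singular. Consider the group
\[
R=\{g: g^{[i]}\in\ncl y\}.
\]
It is non-trivial by Proposition~\ref{PropIsolate}. With $m'$ as in
Definition~\ref{DefSection}, the elements $\tau^{d^i}$ and $\tau^{-m'}y\tau^m$
fix the vertex $(i,0)$ and have the sections $\tau$ and $h$ there. They normalize
$\ncl y$, so $\langle h,\tau\rangle$ normalizes $R$.

Take $g\in R\setminus\{1\}$. It moves a vertex of some level $k$, and after
conjugation by a power of $\tau$ we may assume that it moves $(k,0)$. By
Proposition~\ref{PropIsolate} there is an $h'\in F(h)$ with
$u:=(h')^{[k]}\in\ncl h$. Let $t$ be the integer fixed for $h'$, and put
$u'=(\tau^th'\tau^{-t})^{[k]}$. Then $u,u'\in\langle h,\tau\rangle$ by
\eqref{EqCopy}, so $[[g,u],u']\in R$. The element $g^{-1}u^{-1}g$ is supported on
a vertex disjoint from $(k,0)$, so it commutes with $u$ and $u'$. Therefore
\[
[[g,u],u']=[u,u']=y_*^{[k]}\qquad\text{for }
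y_*=[h',\tau^th'\tau^{-t}]\in\cY,
\]
and $y_*^{[i+k]}\in\ncl y$.

(2) Consider the finitely many $y'\in F(y)$ with $y\in\cY$. For each of them, use
(1) to fix $y_*\in\cY$, a level $j_0$, and an expression of $y_*^{[j_0]}$ as a
product of factors $\tau^t(y')^{\pm1}\tau^{-t}$. Given $y$ and $k$, let $y'$ be as
in Proposition~\ref{PropIsolate}, and apply $h\mapsto h^{[k]}$ to this expression.
By \eqref{EqCopy}, we obtain $y_*^{[k+j_0]}$ as a product of boundedly many
factors $\tau^{d^kt}\bigl((y')^{[k]}\bigr)^{\pm1}\tau^{-d^kt}$ with bounded $t$.
Now insert the short product for $(y')^{[k]}$, and put $j=k+j_0$.
\end{proof}

\section{The Growth Bound}
\label{SecGrowth}

\Intro{We state the main theorem and prove it by running the words of
Section~\ref{SecIsolate} below many vertices at the same time. Each round goes
down further than the previous one, but it multiplies the cost per vertex only by
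a constant.}

\begin{theorem}[Near-Exponential Growth]
\label{ThmMain}
Let $G$ be one of the following groups:
\begin{enumerate}
\item $\IMG(f)$, where $f$ is a postcritically finite polynomial of degree
$d\ge2$ that is not affinely conjugate to $z^d$ or to plus or minus a Chebyshev
polynomial;
\item $K_\nu$, where $\nu\ne\1\ovl\0$ is a $\star$-periodic or preperiodic
kneading sequence, admissible or not.
\end{enumerate}
For every finite generating set of $G$ there is a constant $C$ such that the
growth function satisfies
$v(n)\ge\exp\bigl(n\,e^{-C\sqrt{\log n}}\bigr)$ for all large $n$.
\end{theorem}

These groups are sparse by Propositions~\ref{PropKneading}
and~\ref{PropPolynomial}. A bound of the form \eqref{EqMain} passes from a
finitely generated subgroup to the whole group, and from one generating set to
another, with a different constant. So the theorem will follow from
Proposition~\ref{PropGrowth}.

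For an automorphism $y$, a level $k$ and a set $A\subset\{0,\dots,d^k-1\}$, put
\[
y^{[k,A]}=\prod_{m\in A}\tau^m\,y^{[k]}\,\tau^{-m}.
\]
This element acts as $y$ on the vertices $(k,m)$ with $m\in A$, and as the
identity elsewhere. Fix a group $\Gamma$ with a finite generating set that
contains $\tau$. Let $L(y,k)$ be the largest word length of the elements
$y^{[k,A]}$, or $\infty$ if one of them is not in $\Gamma$. We call
$\kappa(y,k)=L(y,k)/d^k$ the \emph{cost per vertex}.

\begin{lemma}[Many Vertices at Once]
\label{LemParallel}
If $y_*^{[j]}$ is $(C,j)$-short over $y$, then for all $k\ge0$
\[
\kappa(y_*,k+j)\ \le\ C\,\kappa(y,k)+(2C^2+2)\,d^j .
\]
\end{lemma}

\begin{proof}
Write $y_*^{[j]}=\prod_i\tau^{t_i}y^{\varepsilon_i}\tau^{-t_i}$ with at most $C$
factors, $\varepsilon_i=\pm1$ and $|t_i|\le Cd^j$. The map $h\mapsto h^{[k,A]}$
is a homomorphism, and it turns conjugation by $\tau$ into conjugation by
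$\tau^{d^k}$. Hence, for $A\subset\{0,\dots,d^k-1\}$,
\[
y_*^{[k+j,A]}=\bigl(y_*^{[j]}\bigr)^{[k,A]}
=\prod_i\tau^{d^kt_i}\bigl(y^{[k,A]}\bigr)^{\varepsilon_i}\tau^{-d^kt_i}.
\]
This element has length at most $C\,L(y,k)+2C^2d^{k+j}$.

Every $B\subset\{0,\dots,d^{k+j}-1\}$ is a disjoint union of sets $A_u+d^ku$,
where $0\le u<d^j$ and $A_u\subset\{0,\dots,d^k-1\}$. Accordingly
\[
y_*^{[k+j,B]}=\prod_{u=0}^{d^j-1}\tau^{d^ku}\;y_*^{[k+j,A_u]}\;\tau^{-d^ku}.
\]
Therefore $L(y_*,k+j)\le d^j\bigl(C\,L(y,k)+(2C^2+2)d^{k+j}\bigr)$. Now divide by
$d^{k+j}$.
\end{proof}

\begin{proposition}[Growth of Sparse Groups]
\label{PropGrowth}
Let $y$ be a singular element of a sparse group. Then the group
$\Gamma=\langle y,\tau\rangle$ satisfies \eqref{EqMain}.
\end{proposition}

\begin{proof}
Let $\cY$ and $C$ be as in Proposition~\ref{PropReproduce}. By its first part,
there are $y_0\in\cY$ and $k_0\ge0$ with $y_0^{[k_0]}\in\Gamma$. So
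$\kappa_0:=\kappa(y_0,k_0)$ is finite. For $i=1,2,\dots$ the second part provides
$y_i\in\cY$ and $j_i$ with $i\le j_i\le i+C$ such that $y_i^{[j_i]}$ is
$(C,j_i)$-short over $y_{i-1}$. Put $k_i=k_{i-1}+j_i$ and
$\kappa_i=\kappa(y_i,k_i)$. Lemma~\ref{LemParallel} gives
\[
\kappa_i\le C\kappa_{i-1}+(2C^2+2)\,d^{\,i+C}.
\]
Hence there is a constant $B\ge2$ with $\kappa_i\le B^{i+1}$ for all $i$. On the
other hand, $k_i\ge1+2+\dots+i\ge i^2/2$.

Since $y_i\ne1$, the elements $y_i^{[k_i,A]}$ are distinct for distinct $A$. They
all have length at most $n_i:=B^{i+1}d^{k_i}$, so
\[
\log v(n_i)\ge d^{k_i}\log2 .
\]
Given $n\ge n_0$, choose $i$ with $n_i\le n<n_{i+1}$. Then
\[
d^{k_i}\ \ge\ \frac{n}{B^{\,i+2}\,d^{\,i+1+C}}
\qquad\text{and}\qquad
i\le\sqrt{2k_i}\le\sqrt{2\log n/\log d}\,.
\]
Thus $\log v(n)\ge n\,e^{-C'\sqrt{\log n}}$ for a suitable $C'$ and all large
$n$.
\end{proof}

\noindent
This completes the proof of Theorem~\ref{ThmMain}.

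\begin{corollary}[The Volume Exponent]
\label{CorExponent}
The iterated monodromy group of a postcritically finite polynomial is either
infinite cyclic, or infinite dihedral, or it satisfies
\[
\lim_{n\to\infty}\frac{\log\log v(n)}{\log n}=1 .
\]
In particular, the group of $z^2+i$ and the Fabrykowski--Gupta group have
intermediate growth with volume exponent $1$.
\end{corollary}

\begin{proof}
The polynomials excluded in Theorem~\ref{ThmMain} give the first two groups
\cite[Chapter~6]{Nek}. For all others, combine the theorem with the trivial
exponential upper bound. The two named groups have subexponential growth by
\cite{BuP} and \cite{BaP}.
\end{proof}

\Remark
For the Fabrykowski--Gupta group, Theorem~\ref{ThmMain} and \cite{BaP} together
give
\[
n\,e^{-C\sqrt{\log n}}\ \le\ \log v(n)\ \le\ C\,n\,\frac{(\log\log n)^2}{\log n}
\]
for large $n$. We do not know which side is closer to the truth.

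\end{document}
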